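\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\FrG}{\mathbb{F}_2}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Lang}{\mathrm{Lang}}
\newcommand{\Eper}{E_{\mathrm{per}}}
\newcommand{\Espec}{E_{\mathrm{spec}}}
\newcommand{\Edp}{E_{\mathrm{dp}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title[Conjugacy of symbolic systems with specification]{Conjugacy of symbolic systems with specification is neither essentially free nor universal}
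\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the conjugacy relation of symbolic systems with the specification property is Borel bi-reducible with the action of the automorphism group of the full shift on sets of periodic orbits. We deduce that it is not essentially free, which strengthens the theorem of Deka, Kwietniak, Peng and Sabok that it is neither smooth nor treeable. We also answer their question by proving that it is not a universal countable Borel equivalence relation. The same argument shows that conjugacy of minimal symbolic systems and conjugacy of pointed transitive symbolic systems are not universal.
\end{abstract}
\maketitle

\section{Introduction}

Descriptive set theory makes it possible to prove that a classification problem has no solution of a prescribed kind. Let $E$ and $F$ be equivalence relations on standard Borel spaces. A Borel map $\theta$ is a \textbf{homomorphism} from $E$ to $F$ if $x\mathrel{E}y$ implies $\theta(x)\mathrel{F}\theta(y)$. It is a \textbf{reduction} if the converse also holds, and then we write $E\le_B F$. The relations that admit real numbers as complete invariants, that is, reduce to equality on $\mathbb{R}$, are called \textbf{smooth}.

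For Borel equivalence relations with countable classes, the standard levels of complexity are
\[
\text{smooth}\ \subsetneq\ \text{hyperfinite}\ \subsetneq\ \text{treeable}\ \subsetneq\ \text{essentially free}.
\]
A relation is \textbf{essentially free} if it reduces to the orbit relation of a free Borel action of some countable group. The \textbf{treeable} relations are those that reduce to $E_{\infty T}$, the orbit relation of the free group $\FrG$ on the free part of $2^{\FrG}$ \cite[Section 3]{JKL}. At the top are the \textbf{universal} relations, to which all countable Borel equivalence relations reduce. Thomas \cite{Thomas} proved that these are not essentially free. We will also use \textbf{weak reductions}, which are countable-to-one Borel homomorphisms. Every reduction between countable Borel equivalence relations is a weak reduction.

Many conjugacy problems in dynamics lie far above these levels. Isomorphism of ergodic transformations is not Borel \cite{FRW}. Neither is conjugacy of minimal Cantor systems \cite{DGKKK}, which was recently shown to be as complicated as isomorphism of countable graphs \cite{Dai}. For symbolic systems, however, conjugacy is a countable Borel equivalence relation, and Clemens \cite{Clemens} proved that it is universal. Much less is known under dynamical assumptions. Conjugacy of minimal symbolic systems is not smooth \cite{GJS}, and there are upper bounds for special classes of Toeplitz systems \cite{ST,Kaya}. Whether it is universal is recorded as an open problem in \cite[Section 1]{DKPS}.

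Problem 32 on Bowen's list asks for a classification of symbolic systems with the \textbf{specification property}, which he introduced in \cite{Bowen}. Deka, Kwietniak, Peng and Sabok \cite{DKPS} proved that conjugacy of these systems is not smooth, and indeed not treeable. Li \cite{Li} adapted their method to transitive one-sided systems. To our knowledge, non-treeability is the best lower bound so far, and no upper bound below universality was known. The last section of \cite{DKPS} reports that an announced proof of universality contained a mistake, and asks whether the relation is universal. Our main result improves the lower bound and answers this question in the negative.

\begin{theorem}\label{main}
Let $A$ be an alphabet with at least two symbols, and let $\Espec(A)$ be the conjugacy relation of symbolic systems over $A$ with the specification property.
\begin{enumerate}
\item[(i)] $\Espec(A)$ is not essentially free. In fact, it has no weak reduction to the orbit relation of a free Borel action of a countable group.
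\item[(ii)] $\Espec(A)$ is not universal. In fact, $E_{\infty T}$ has no weak reduction to it.
\end{enumerate}
\end{theorem}

The lower bounds in \cite{DKPS} come from complicated subrelations of conjugacy. We identify the relation itself, up to bi-reducibility. Write $\Eper(A)$ for the orbit relation of the action of $\Aut(A^\Z)$ on the space of all shift-invariant sets of periodic points of $A^\Z$. Write $\Edp(A)$ for conjugacy of symbolic systems over $A$ with dense periodic points.

\begin{theorem}\label{exact}
For all alphabets $A$ and $B$ with at least two symbols, the relations $\Eper(A)$, $\Espec(B)$ and $\Edp(B)$ are Borel bi-reducible.
\end{theorem}

In particular, the complexity of Bowen's problem does not depend on the alphabet. We obtain Theorem \ref{main}(i) by finding uncountably many actions of Kazhdan groups inside $\Eper(A)$ and applying Ioana's cocycle superrigidity theorem \cite{Ioana}.

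Finally, Theorem \ref{main}(ii) is a special case of a more general result. A symbolic system is \textbf{entropy minimal} if all its proper subsystems have strictly smaller entropy. This class contains the systems with specification and, vacuously, the minimal systems.

\begin{theorem}\label{nonuniversal}
There is no weak reduction of $E_{\infty T}$ to conjugacy of entropy minimal symbolic systems, or to conjugacy of pointed transitive symbolic systems, even if the alphabet is allowed to vary. In particular, conjugacy of minimal symbolic systems is not a universal countable Borel equivalence relation.
\end{theorem}

This settles the problem on minimal systems mentioned above. It also refutes the suggestion in the last section of \cite{DKPS} that conjugacy of pointed transitive symbolic systems is universal. The proof is a counting argument. A long typical word reveals the short words of an entropy minimal system, and following it through $n$ block codes of bounded radius takes only $O(n)$ further letters. This is too little information to describe $n$ coordinates of a Bernoulli shift with a sufficiently large base.

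\section{Notation and preliminaries}

An \textbf{alphabet} is a finite set with at least two elements. The shift on $A^\Z$ is given by $\sigma(x)(i)=x(i+1)$. A \textbf{symbolic system} over $A$ is a nonempty closed set $X\subseteq A^\Z$ with $\sigma(X)=X$, and the space of these carries the Vietoris topology. We write $\Lang(X)$ for the set of finite words occurring in points of $X$, and $\Lang_n(X)$ for those of length $n$. A \textbf{pointed transitive} symbolic system is a symbolic system with a distinguished point whose forward orbit is dense. Conjugacies of pointed systems must match the distinguished points.

A \textbf{block code of radius $r$} is a map $F\colon A^\Z\to A^\Z$ that commutes with $\sigma$ and for which $F(x)(0)$ depends only on $x[-r,r]$. By the Curtis--Hedlund--Lyndon theorem, every conjugacy between symbolic systems over $A$ is the restriction of a block code. The invertible block codes form the countable group $\Aut(A^\Z)$.

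Put $P_m(A)=\{x\in A^\Z:\sigma^m x=x\}$ and $P(A)=\bigcup_{m\ge1}P_m(A)$. Let $\cR(A)\subseteq 2^{P(A)}$ be the compact space of shift-invariant subsets of $P(A)$. Thus $R,R'\in\cR(A)$ are $\Eper(A)$-related if $\varphi(R)=R'$ for some $\varphi\in\Aut(A^\Z)$.

The \textbf{entropy} of $X$ is
\[
h(X)=\lim_n\tfrac1n\log|\Lang_n(X)|=\inf_n\tfrac1n\log|\Lang_n(X)|.
\]
The entropy $h(\nu)$ of a shift-invariant probability measure $\nu$ on $A^\Z$ is an affine, upper semicontinuous function of $\nu$, and $h(X)$ is its maximum over the measures supported on $X$ \cite[Chapter 8]{Walters}.

We use the Lusin--Novikov theorem \cite[Theorem 18.10]{Kechris}. It implies that the domain of a countable-to-one Borel map splits into countably many Borel sets on which the map is injective.

\section{Specification}

By \cite[Section 3]{DKPS}, a symbolic system $X$ has the specification property if and only if there is $k\in\N$, called a \textbf{gap}, such that for all $u,v\in\Lang(X)$ some word $c$ of length $k$ satisfies $ucv\in\Lang(X)$. We need two well-known consequences, the first of which goes back to Bertrand \cite{Bertrand}. We include their short proofs.

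\begin{proposition}\label{basic}
A symbolic system $X$ with the specification property has dense periodic points and is entropy minimal.
\end{proposition}

\begin{proof}
Let $k$ be a gap. Choose $u,v\in\Lang(X)$ so that the nonempty set $J(u,v)=\{c\in A^k:ucv\in\Lang(X)\}$ has the least possible size, and fix $c$ in this set. If $u',v'\in\Lang(X)$, where $u'$ ends with $u$ and $v'$ begins with $v$, then $J(u',v')\subseteq J(u,v)$, so the two sets are equal. Every nonempty $w\in\Lang(X)$ occurs in some $t\in\Lang(X)$ that begins with $v$ and ends with $u$. By induction $(tc)^nt\in\Lang(X)$ for all $n$. Hence $w$ occurs in a periodic point of $X$.

Next put $h=h(X)$. Gluing $j$ words gives $|\Lang_{j(n+k)}(X)|\ge|\Lang_n(X)|^j$, so $|\Lang_n(X)|\le e^{h(n+k)}$. Suppose that a proper subsystem $Y$ has entropy $h$, so that $|\Lang_n(Y)|\ge e^{hn}$ for all $n$. Take $w\in\Lang(X)\setminus\Lang(Y)$ and put $m=|w|+2k$. For $0\le i<j$, $u\in\Lang_{im}(Y)$ and $v\in\Lang_{(j-1-i)m}(Y)$, choose a word $ucwc'v\in\Lang_{jm}(X)$ with $|c|=|c'|=k$. This word determines $i$ as the largest integer such that its prefix of length $im$ lies in $\Lang(Y)$. It therefore determines $u$ and $v$ too. Thus $je^{h(j-1)m}\le e^{h(jm+k)}$, which is false for large $j$.
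\end{proof}

\section{Systems with specification built from periodic points}

In this section we associate a system with specification to every set of periodic orbits. As in \cite{DKPS}, we forbid certain words between two markers. Automorphisms will act on these words by the conveyor belt method of Kim and Roush \cite{KR}; see also \cite{Salo}. The two sides of our belts run at different speeds, and this will allow us to recover an automorphism from an arbitrary conjugacy.

Fix alphabets $A$ and $B$, and name two symbols of $B$ as $0$ and $1$. Put $C=A^3$, let $\#$ be a new symbol, and choose $k$ with $2^k>|C|$. Assign to the symbols $c\in C\cup\{\#\}$ distinct words $c_\flat$ of the form
\[
110\,e_10\,e_20\cdots e_k0,\qquad e_i\in\{0,1\}.
\]
We call these words \textbf{blocks} and write $q=2k+3$ for their length. A block ends with $0$ and contains $11$ only at its beginning. Consequently,
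\begin{equation}\label{disjoint}
\text{distinct occurrences of blocks in a point of $B^\Z$ are disjoint.}
\end{equation}
We extend $\flat$ to words by concatenation. For $y\in C^\Z$, the point $y_\flat\in B^\Z$ carries $y(i)_\flat$ on $[qi,q(i+1))$.

For a set $W$ of finite words over $C$, call the words $(\#w\#)_\flat$ with $w\in W$ \textbf{forbidden}. Let $Z(W)\subseteq B^\Z$ consist of the points that contain no forbidden word.

\begin{lemma}\label{language}
A word over $B$ belongs to $\Lang(Z(W))$ if and only if it contains no forbidden word. The system $Z(W)$ has the specification property.
\end{lemma}

\begin{proof}
A forbidden word begins with $1$, ends with $0$, has length at least $2q$, and contains neither $111$ nor $0^q$. Suppose that $u$ and $v$ contain no forbidden word. Then neither does $\cdots000\,u\,111\cdots$, which proves the first assertion.

Now consider $u\,111\,0^q\,v$. A forbidden word starting in $u$ can neither end in the displayed $111$ nor contain it, so it would lie in $u$. One starting in $111$ would contain $0^q$, and none starts in $0^q$ or in $v$. Hence $q+3$ is a gap.
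\end{proof}

Define $\beta\colon A^\Z\to C^\Z$ by
\[
\beta(x)(i)=\big(x(i),\,x(-2i-1),\,x(-2i-2)\big).
\]
Note that $\beta(P_m(A))\subseteq P_m(C)$. Put $m_j=(j+5)!$ for $j\in\N$. For $R\in\cR(A)$ let
\[
R_j=\begin{cases}P_{m_j}(A)&\text{if $j$ is even},\\ R\cap P_{m_j}(A)&\text{if $j$ is odd},\end{cases}
\]
and define
\[
Z_R=Z\big(\{\beta(x)[0,2m_j): j\in\N,\ x\in R_j\}\big).
\]
The odd indices record $R$, and the even indices serve to restrict the possible conjugacies. By Lemma \ref{language}, each $Z_R$ has the specification property and the map $R\mapsto Z_R$ is continuous.

\begin{proposition}\label{forward}
For every $\varphi\in\Aut(A^\Z)$ there is $\widehat\varphi\in\Aut(B^\Z)$ such that $\widehat\varphi(Z_R)=Z_{\varphi(R)}$ for all $R\in\cR(A)$.
\end{proposition}

\begin{proof}
Let $z\in B^\Z$. Call $p\in\Z$ a \textbf{cell} if $z[p,p+q)=c_\flat$ for some $c=(c_0,c_1,c_2)\in C$. This cell has three \textbf{slots} $(p,0),(p,1),(p,2)$, which carry the letters $c_0,c_1,c_2$. Define a permutation $\tau$ of the slots by $\tau(p,2)=(p,1)$ and
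\begin{align*}
\tau(p,0)&=\begin{cases}(p+q,0)&\text{if $p+q$ is a cell},\\(p,2)&\text{otherwise},\end{cases}\\
\tau(p,1)&=\begin{cases}(p-q,2)&\text{if $p-q$ is a cell},\\(p,0)&\text{otherwise}.\end{cases}
\end{align*}
For a slot $e$, define $x_e\in A^\Z$ by letting $x_e(i)$ be the letter carried by $\tau^i(e)$. Obtain $\widehat\varphi(z)$ by rewriting the blocks at all cells so that each slot $e$ carries $\varphi(x_e)(0)$, leaving the rest of $z$ unchanged. Since $\tau$ and $\tau^{-1}$ are given by local rules, $\widehat\varphi$ is a block code.

By \eqref{disjoint}, the points $z$ and $\widehat\varphi(z)$ have the same cells and the same occurrences of $\#_\flat$. As $x_{\tau(e)}=\sigma(x_e)$, the sequence read from $e$ in $\widehat\varphi(z)$ is $\varphi(x_e)$. Hence $\widehat{\varphi^{-1}}$ is the inverse of $\widehat\varphi$.

Suppose that $z$ contains $(\#w\#)_\flat$, where $w=\beta(x)[0,n)$, $n=2m_j$ and $x\in R_j$. The slots of this occurrence form one cycle of $\tau$. Starting from the first slot, they carry
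\[
x(0),\dots,x(n-1),x(-2n),x(-2n+1),\dots,x(-1).
\]
Since $\sigma^nx=x$, the sequence read from that slot is $x$. So $\widehat\varphi$ replaces $w$ with $\beta(\varphi(x))[0,n)$, and $\varphi(x)\in\varphi(R)_j$. We have shown that $z\notin Z_R$ implies $\widehat\varphi(z)\notin Z_{\varphi(R)}$. Applying this to $\varphi^{-1}$ gives the converse.
\end{proof}

\section{The complexity of the classification problem}

We now prove the converse of Proposition \ref{forward}, keeping the notation of the previous section.

\begin{proposition}\label{backward}
If $R,R'\in\cR(A)$ and $Z_R$ is conjugate to $Z_{R'}$, then $\varphi(R)=R'$ for some $\varphi\in\Aut(A^\Z)$.
\end{proposition}

The first step uses the familiar principle that a conjugacy changes the length of a minimal forbidden word by a bounded amount; compare \cite{BMRS}. Note that for $y\in C^\Z$ the point $y_\flat$ does not contain $\#_\flat$, so it belongs to every $Z_R$.

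\begin{lemma}\label{match}
Let $\psi\colon Z_R\to Z_{R'}$ be a conjugacy. There is $L\in\N$ such that for all sufficiently large $j$ and all $x\in R_j$ we have
\begin{equation}\label{matching}
\sigma^a\psi(\beta(x)_\flat)=\beta(x')_\flat
\end{equation}
for some $x'\in R'_j$ and some integer $a\in[-L,L]$, where $a$ is determined by $x[-L,L]$.
\end{lemma}

\begin{proof}
Extend $\psi$ and $\psi^{-1}$ to block codes $F$ and $G$ of radius $r$. Put $d=r+q$ and $L=4d$. Take $j$ so large that $m_j>4d$ and $|m_j-m_i|>d$ for all $i\ne j$, and put $N=2m_jq$. Given $x\in R_j$, let $w=\beta(x)[0,2m_j)$. Let $z\in B^\Z$ carry $(\#w\#)_\flat$ on $I=[-q,N+q)$ and $0$ elsewhere.

The only occurrence of a forbidden word of $Z_R$ in $z$ is the one on $I$. By Lemma \ref{language}, the restriction of $z$ to any finite interval that does not contain $I$ belongs to $\Lang(Z_R)$. This applies to all intervals of length $4r+1$, so $GF(z)=z$. Since $z\notin Z_R$, it follows that $F(z)\notin Z_{R'}$. Let $I'$ be an interval on which $F(z)$ carries a forbidden word of $Z_{R'}$.

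We have $I\subseteq I'+[-r,r]$, since otherwise the restriction of $F(z)$ to $I'$ would belong to $\Lang(Z_{R'})$. On the other hand, $F(z)$ is constant outside $I+[-r,r]$, and a forbidden word has no constant subword of length $q$. Hence $I'\subseteq I+[-d,d]$. Corresponding endpoints of $I$ and $I'$ therefore differ by at most $d$. All forbidden words have lengths of the form $(2m_i+2)q$, so our choice of $j$ gives $I'=I+a$ with $|a|\le d$. The word on $I'$ is then $(\#w'\#)_\flat$, where $w'=\beta(x')[0,2m_j)$ for some $x'\in R'_j$.

Both sides of \eqref{matching} agree with $\sigma^aF(z)$ on $[2d,N-2d)$. Both have period $N/2$, and this interval has length at least $N/2$. So they are equal.

Finally, \eqref{disjoint} shows that $a$ is the largest $b\in[-d,d]$ with $F(z)[b-q,b)=\#_\flat$. Thus $a$ is determined by the coordinates of $z$ smaller than $2d$. These are determined by $\beta(x)[0,2d)$, and hence by $x[-L,L]$.
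\end{proof}

The next lemma is where the two speeds matter. Let $\pi\colon C^\Z\to A^\Z$ be the projection that keeps the first entry of each triple, so that $\pi\beta(x)=x$.

\begin{lemma}\label{windows}
Let $\rho\in\N$ and $l>4\rho+4$. Consider the pairwise disjoint sets
\[
I_t=tl+[-2\rho-2,2\rho+2]+5l\Z,\qquad 0\le t\le4.
\]
\begin{enumerate}
\item[(a)] For $x\in P_{5l}(A)$, the word $\beta(x)[l-\rho,l+\rho]$ depends only on the restriction of $x$ to $I_1\cup I_3$.
\item[(b)] Every word over $C$ of length $2\rho+1$ equals $\beta(x)[3l-\rho,3l+\rho]$ for some $x\in P_{5l}(A)$. The first entries of its triples constrain $x$ only on $I_3$, and the other entries constrain $x$ only on $I_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in P_{5l}(A)$ and $|i|\le\rho$ we have
\begin{align*}
\beta(x)(l+i)&=\big(x(l+i),\,x(3l-2i-1),\,x(3l-2i-2)\big),\\
\beta(x)(3l+i)&=\big(x(3l+i),\,x(4l-2i-1),\,x(4l-2i-2)\big).
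\end{align*}
As $i$ varies, the arguments of $x$ in the second line are distinct modulo $5l$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{backward}]
Let $\psi\colon Z_R\to Z_{R'}$ be a conjugacy, and put $Y=\{y_\flat:y\in C^\Z\}$. Then $\sigma^qY=Y$, and the compact sets $Y,\sigma Y,\dots,\sigma^{q-1}Y$ are pairwise disjoint by \eqref{disjoint}. By Lemma \ref{windows}(b), the shifts of the points $\beta(x)$, where $x\in P_{m_j}(A)$ and $j$ ranges over the large even numbers, are dense in $C^\Z$. Lemma \ref{match} therefore gives $\psi(Y)\subseteq\bigcup_i\sigma^iY$. Since $\sigma^q$ has a dense orbit in $Y$, we get $\psi(Y)\subseteq\sigma^iY$ for a single $i$. The same reasoning applies to $\psi^{-1}$, so $\psi(Y)=\sigma^iY$.

Replacing $\psi$ by $\sigma^{-i}\psi$, we may assume that $\psi(Y)=Y$. Then $\psi(y_\flat)=\Psi(y)_\flat$ for some $\Psi\in\Aut(C^\Z)$. Apply Lemma \ref{match} to this $\psi$. The number $a$ must be a multiple of $q$, so for large $j$ and $x\in R_j$ we have
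\begin{equation}\label{matching2}
\sigma^b\Psi(\beta(x))=\beta(x'),
\end{equation}
where $x'\in R'_j$, $|b|\le L$, and $b$ is determined by $x[-L,L]$.

\begin{claim}
If $y_1,y_2\in C^\Z$ and $\pi(y_1)=\pi(y_2)$, then $\pi\Psi(y_1)=\pi\Psi(y_2)$.
\end{claim}

\begin{proof}
It suffices to prove equality at the coordinate $0$. Let $s$ be a radius of $\Psi$ and put $\rho=L+s+1$. Take an even $j$ so large that \eqref{matching2} holds and $l=m_j/5$ exceeds $4\rho+4$. Fix $\alpha\in A$, and let $b$ be the exponent in \eqref{matching2} for the points that are equal to $\alpha$ throughout $[-L,L]$.

By Lemma \ref{windows}(b) there are $x_1,x_2\in P_{5l}(A)=R_j$ that are equal to $\alpha$ outside $I_3\cup I_4$ and satisfy
\[
\beta(x_t)(3l-1+b+i)=y_t(i)\qquad\text{for } |i|\le s,\ t=1,2.
\]
Since $\pi(y_1)=\pi(y_2)$, we can choose them to agree outside $I_4$. Both satisfy \eqref{matching2} with the same $b$. Reading the first entry of \eqref{matching2} at $3l-1$, we obtain
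\[
x_t'(3l-1)=\pi\Psi(y_t)(0).
\]
However, $x_t'(3l-1)=x_t'(-2l-1)$ is also the second entry of
\[
\beta(x_t')(l)=\Psi(\beta(x_t))(l+b).
\]
By Lemma \ref{windows}(a), this depends only on the restriction of $x_t$ to $I_1\cup I_3$. So it is the same for $t=1$ and $t=2$.
\end{proof}

By the claim, $\pi\Psi=\varphi\pi$ for a block code $\varphi$ on $A^\Z$. Symmetrically, $\pi\Psi^{-1}=\varphi'\pi$ for a block code $\varphi'$. As $\pi$ is onto, $\varphi$ and $\varphi'$ are mutually inverse.

Let $x\in R$. Then $x\in R_j$ for all large odd $j$, and applying $\pi$ to \eqref{matching2} gives $\sigma^b\varphi(x)=x'\in R'$. Since $R'$ is shift-invariant, $\varphi(x)\in R'$. Thus $\varphi(R)\subseteq R'$, and symmetrically $\varphi^{-1}(R')\subseteq R$.
\end{proof}

For the upper bound we need to extend conjugacies to automorphisms. This becomes possible after adding a blank track, by the standard device of reversible computation \cite{Bennett}.

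\begin{lemma}\label{extend}
For every alphabet $B$ we have $\Edp(B)\le_B\Eper(B\times B)$.
\end{lemma}

\begin{proof}
Regard $B$ as a cyclic group, and write $\bar0\in B^\Z$ for the zero sequence. Send $X$ to the set of periodic points of $X\times\{\bar0\}$. This map is Borel. If an automorphism matches the sets assigned to $X$ and $X'$, then it matches their closures $X\times\{\bar0\}$ and $X'\times\{\bar0\}$, so $X$ and $X'$ are conjugate.

Conversely, let $F$ and $G$ be block codes that restrict to a conjugacy $X\to X'$ and to its inverse. The map
\[
\Phi(x,y)=\big(y+F(x),\ x-G(y+F(x))\big)
\]
is the composition of two shears and the exchange of coordinates, so it belongs to $\Aut((B\times B)^\Z)$. For $x\in X$ we have $\Phi(x,\bar0)=(F(x),\bar0)$. Hence $\Phi$ matches the sets assigned to $X$ and $X'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
We show that
\[
\Eper(A)\le_B\Espec(B)\le_B\Edp(B)\le_B\Eper(B\times B)\le_B\Eper(A).
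\]
The first reduction is $R\mapsto Z_R$, by Propositions \ref{forward} and \ref{backward}. The second is the inclusion, by Proposition \ref{basic}, and the third is Lemma \ref{extend}.

The conjugacy in Proposition \ref{forward} is an automorphism of $B^\Z$, and $Z_R$ is the closure of its periodic points. So $R\mapsto Z_R\cap P(B)$ reduces $\Eper(A)$ to $\Eper(B)$. This holds for any two alphabets, which gives the last reduction.
\end{proof}

\section{A strengthening of non-treeability}

In this section we prove Theorem \ref{main}(i). We follow the strategy of Thomas \cite{Thomas}: by cocycle superrigidity, a single countable group would have to accommodate uncountably many finitely generated groups. Thomas used Bernoulli actions, and we use profinite actions instead. We rely on two published results.

\begin{theorem}[Ershov and Jaikin-Zapirain \cite{EJ}]\label{EJ}
If $\mathcal{O}$ is a finitely generated associative ring with identity, then the group $\mathrm{EL}_3(\mathcal{O})$ generated by the elementary $3\times3$ matrices over $\mathcal{O}$ has property (T). In particular, it is finitely generated.
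\end{theorem}

\begin{theorem}[Ioana {\cite[Theorem B]{Ioana}}]\label{Ioana}
Let an infinite countable group $\Lambda$ with property (T) have a free ergodic probability measure preserving action on $K$ which is an inverse limit of actions on finite sets $K_n$. Let $c\colon\Lambda\times K\to H$ be a measurable cocycle into a countable group. Then there are $n$ and a measurable $f\colon K\to H$ such that $f(\gamma g)c(\gamma,g)f(g)^{-1}$ agrees almost everywhere with the lift of a cocycle $\Lambda\times K_n\to H$.
\end{theorem}

Write $\Z_2$ for the field with two elements. For $n\ge1$, let $u_n,v_n\in M_n(\Z_2)$ be the operators given by $(u_n\xi)(i)=\xi(i-1)$ and $(v_n\xi)(i)=\xi(i+1)$ for $1\le i\le n$, where $\xi(0)=\xi(n+1)=0$. Let $\mathcal{O}$ be the unital subring of $\prod_{n\ge1}M_n(\Z_2)$ generated by $u=(u_n)$ and $v=(v_n)$, and put
\[
\Gamma=\mathrm{EL}_3(\mathcal{O})\le\prod_{n\ge1}G_n,\qquad G_n=\mathrm{GL}_3(M_n(\Z_2)).
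\]
Elementary groups over matrix rings were used in a similar way by Kassabov \cite{Kassabov} to construct expanders. The group $G_n$ acts linearly and faithfully on $(\Z_2^n)^3$, which we identify with the set of words of length $n$ over $\Z_2^3$. For the rest of this section, let $A=\Z_2^3\cup\{\#\}$.

\begin{lemma}\label{group}
\begin{enumerate}
\item[(a)] For each $n\ge1$ there is $\gamma_n\in\Gamma$ whose $m$-th coordinate is nontrivial exactly when $m=n$.
\item[(b)] For each $\gamma\in\Gamma$ there is an automorphism of $A^\Z$ that preserves the positions of $\#$ and replaces every occurrence of $\#w\#$, where $w\in(\Z_2^3)^n$ and $n\ge1$, with $\#(\gamma(n)w)\#$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The operators $1-u_mv_m$ and $1-v_mu_m$ are the projections onto the first and the last coordinate of $\Z_2^m$. Hence the $m$-th coordinate of $(1-vu)u^{n-1}(1-uv)$ is nonzero exactly when $m=n$. Let $\gamma_n$ be an elementary matrix with this off-diagonal entry.

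(b) We may assume that $\gamma$ is elementary, with entry $p(u,v)$ in position $(i,j)$, where $i\ne j$ and $p$ is a noncommutative polynomial. A point $x\in A^\Z$ consists of the set $D=\{t:x(t)\ne\#\}$ together with three functions $\xi_1,\xi_2,\xi_3\in\Z_2^D$. Define operators $u_D,v_D$ on $\Z_2^D$ by the formulas for $u_n,v_n$, reading values outside $D$ as $0$. The map that keeps $D$ and adds $p(u_D,v_D)\xi_j$ to $\xi_i$ is a block code and an involution. It acts as $\gamma(n)$ on each maximal interval of $D$ of length $n$.
\end{proof}

For an infinite set $S$ of positive integers, let $\Gamma_S$ and $N_S$ be the image and the kernel of the projection $\Gamma\to\prod_{n\in S}G_n$. Let $K_S$ be the closure of $\Gamma_S$, with its Haar measure. The group $\Gamma_S$ has property (T) by Theorem \ref{EJ}, and it is infinite by Lemma \ref{group}(a). Its action on $K_S$ by left translation is free and ergodic. This action is the inverse limit of the actions on $K_S/U$, where $U$ runs through a decreasing basis of open normal subgroups. So Theorem \ref{Ioana} applies to it.

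\begin{lemma}\label{embed}
There is a continuous injective homomorphism $\iota_S$ from the orbit relation of $\Gamma_S$ on $K_S$ to $\Eper(A)$.
\end{lemma}

\begin{proof}
For each $n$ fix a basis $e_1,\dots,e_{3n}$ of $(\Z_2^3)^n$. For $g\in G_n$, let $O(g)$ be the periodic orbit obtained by repeating the word
\[
\#\,\#(ge_1)\,\#(ge_2)\cdots\#(ge_{3n}).
\]
This orbit determines $n$ and $g$. Hence the map $\iota_S(g)=\bigcup_{n\in S}O(g(n))$ on $K_S$ is injective and continuous. The automorphism associated with $\gamma$ in Lemma \ref{group}(b) sends $\iota_S(g)$ to $\iota_S(\gamma g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Theorem \ref{exact} it suffices to treat $\Eper(A)$ for the present alphabet $A$. Suppose that $\theta$ is a weak reduction of $\Eper(A)$ to the orbit relation of a free Borel action of a countable group $H$.

Fix an infinite $S$. By freeness, the equation
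\[
\theta\iota_S(\gamma g)=c(\gamma,g)\cdot\theta\iota_S(g)
\]
defines a Borel cocycle $c\colon\Gamma_S\times K_S\to H$. Theorem \ref{Ioana} gives a map $f\colon K_S\to H$, which we may take to be Borel, an open normal subgroup $U$ of $K_S$, and a cocycle $\Gamma_S\times K_S/U\to H$. Let $\Delta_S\le\Gamma$ be the preimage of $U$, a subgroup of finite index. It fixes the point $U\in K_S/U$, so evaluating the last cocycle at this point gives a group homomorphism $\delta_S\colon\Delta_S\to H$ with $N_S\le\ker\delta_S$. The map $\theta'(g)=f(g)\cdot\theta\iota_S(g)$ is countable-to-one, and for almost every $g\in U$ we have
\begin{equation}\label{equivariant}
\theta'(\gamma g)=\delta_S(\gamma)\cdot\theta'(g)\qquad\text{for all }\gamma\in\Delta_S.
\end{equation}

Choose a Borel set $V\subseteq U$ of positive measure on which $\theta'$ is injective and \eqref{equivariant} holds. If $\gamma\in\ker\delta_S$ and both $g$ and $\gamma g$ lie in $V$, then $\gamma g=g$, so $\gamma\in N_S$. Thus the translates of $V$ by the elements of $\ker\delta_S/N_S$ are pairwise disjoint. It follows that
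\begin{equation}\label{finite}
\text{the image of $\ker\delta_S$ in $\Gamma_S$ is finite.}
\end{equation}

The finitely generated group $\Gamma$ has countably many subgroups of finite index. Each is finitely generated, and so has countably many homomorphisms to $H$. Hence uncountably many sets $S$ give the same pair $(\Delta_S,\delta_S)$. Among them are sets $S$ and $T$ with $S\setminus T$ infinite. The elements $\gamma_n$ with $n\in S\setminus T$ belong to $N_T\le\ker\delta_T=\ker\delta_S$, and their images in $\Gamma_S$ are distinct. This contradicts \eqref{finite}.
\end{proof}

\section{Entropy minimal systems and pointed systems}

We turn to Theorem \ref{nonuniversal}. This section does not depend on the previous three. The following definition isolates what the proof uses.

\begin{definition}
A countable Borel equivalence relation $E$ on $\cX$ is \textbf{readable} if there are an alphabet $A$, a Borel set $\cM\subseteq\cX\times\mathrm{Prob}(A^\Z)$ with nonempty sections $\cM_X$, and Borel maps $\lambda_k$, $k\in\N$, from $\cX$ to finite sets, such that the following hold.
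\begin{enumerate}
\item[(R1)] The maps $\lambda_k$ separate points, and $\lambda_k$ is a function of $\lambda_{k+1}$.
\item[(R2)] If $X\mathrel{E}X'$, then $F_*\cM_X\subseteq\cM_{X'}$ for some block code $F$.
\item[(R3)] For every $k$ there are functions $d_{k,N}$, $N\in\N$, from $A^{2N+1}$ to the codomain of $\lambda_k$ such that every $X\in\cX$ satisfies, for all sufficiently large $N$,
\begin{equation}\label{read}
\nu\big(\{z:d_{k,N}(z[-N,N])=\lambda_k(X)\}\big)\ge\tfrac12\qquad\text{for all }\nu\in\cM_X.
\end{equation}
\end{enumerate}
\end{definition}

\begin{lemma}\label{readable}
For a fixed alphabet $A$, conjugacy of entropy minimal symbolic systems and conjugacy of pointed transitive symbolic systems are readable.
\end{lemma}

\begin{proof}
A pointed transitive system is determined by its distinguished point $x$. Let its section of $\cM$ consist of the point mass at $x$, and let $\lambda_k$ take the value $x[-k,k]$. For $N\ge k$, let $d_{k,N}$ be restriction to $[-k,k]$. The three conditions are immediate.

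For the other class, write $X_w$ for the set of points of $X$ that omit the word $w$. Then $X$ is entropy minimal if and only if, for each $w\in\Lang(X)$, either $X_w=\emptyset$ or $h(X_w)<h(X)$. This is a Borel condition. Let $\cM_X$ be the set of invariant probability measures $\nu$ with $\nu(X)=1$ and $h(\nu)=h(X)$. The set $\cM$ is Borel, and its sections are nonempty and compact. Put $\lambda_k(X)=\Lang_k(X)$, and let $d_{k,N}(u)$ be the set of subwords of $u$ of length $k$. Condition (R1) is clear, and (R2) holds because conjugacies preserve entropy.

Let $\nu\in\cM_X$ and $w\in\Lang(X)$. If $t=\nu(X_w)$ were positive, then affinity of entropy would give
\[
h(\nu)\le t\,h(X_w)+(1-t)h(X)<h(X).
\]
So $\nu$-almost every point contains every word of $\Lang(X)$. The left-hand side of \eqref{read} is therefore a continuous function of $\nu\in\cM_X$ that increases to $1$ as $N\to\infty$. By Dini's theorem the convergence is uniform on $\cM_X$, which proves (R3).
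\end{proof}

Let $\Omega=[0,1)^{\FrG}$, with the product $\mu$ of Lebesgue measures and the action $(\gamma\omega)(\delta)=\omega(\gamma^{-1}\delta)$. This action preserves $\mu$, is ergodic, and is free almost everywhere. Let $\Sigma$ consist of the two free generators and their inverses. A \textbf{path with $n$ vertices} from $\omega$ is a sequence $\omega_i=s_i\cdots s_1\omega$, $0\le i<n$, where $s_{n-1}\cdots s_1$ is a reduced word over $\Sigma$. For a Borel set $V\subseteq\Omega$, let $V_n$ be the set of points from which there is a path with $n$ vertices, all in $V$. The next lemma is a standard fact about invariant percolation on trees; see \cite{Haggstrom}.

\begin{lemma}\label{paths}
If $\mu(V)>3/4$, then $\inf_n\mu(V_n)>0$.
\end{lemma}

\begin{proof}
Consider the graph on $V$ that joins $\omega$ to $s\omega$ whenever $s\in\Sigma$ and both points lie in $V$. The sets $V_n$ decrease. If their intersection is null, then almost every point of $V$ lies in a component that is a finite tree. A finite tree has average degree less than $2$. As $\mu$ is invariant, averaging over components gives $\int_V\deg\,d\mu\le2$. But
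\[
\int_V\deg\,d\mu=\sum_{s\in\Sigma}\mu(V\cap s^{-1}V)\ge4(2\mu(V)-1)>2.\qedhere
\]
\end{proof}

\begin{theorem}\label{bernoulli}
Let $E$ be readable and let $\Omega_0\subseteq\Omega$ be an invariant conull Borel set. There is no weak reduction of the orbit relation of $\FrG$ on $\Omega_0$ to $E$.
\end{theorem}

\begin{proof}
Suppose that $\theta\colon\Omega_0\to\cX$ is a weak reduction. Choose a Borel map $\ell\colon\Omega_0\to\N$ such that $(\theta,\ell)$ is injective. We make three choices, and their order is important. Each condition on $\omega$ below is Borel or coanalytic, and hence measurable.

First, there are only countably many block codes. So by (R2) we can choose $L\in\N$ and a finite set $\cF$ of block codes such that, outside a set of measure less than $1/20$,
\begin{enumerate}
\item[(a)] $\ell(\omega)<L$, and for each $s\in\Sigma$ some $F\in\cF$ satisfies $F_*\cM_{\theta(\omega)}\subseteq\cM_{\theta(s\omega)}$.
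\end{enumerate}
Let $r$ be a common radius of the codes in $\cF$. Put $Q=8L|\cF||A|^{2r}$, fix an integer $M>Q^2$, and define $\chi(\omega)=\lfloor M\omega(1)\rfloor$. The random variables $\omega\mapsto\chi(\gamma\omega)$, for $\gamma\in\FrG$, are independent and uniformly distributed on $M$ values.

Second, by (R1) the countable partitions of $\Omega_0$ induced by the maps $(\lambda_k\circ\theta,\ell)$ increase with $k$ and separate points. So they generate the Borel $\sigma$-algebra. By martingale convergence there are $k$ and a function $D$ such that, outside a set of measure less than $1/20$,
\begin{enumerate}
\item[(b)] $\chi(\omega)=D(\lambda_k(\theta(\omega)),\ell(\omega))$.
\end{enumerate}

Third, by (R3) there is $N$ such that, outside a set of measure less than $1/20$,
\begin{enumerate}
\item[(c)] condition \eqref{read} holds for $X=\theta(\omega)$.
\end{enumerate}

Let $V\subseteq\Omega_0$ be a Borel set with $\mu(V)>3/4$ on which (a), (b) and (c) hold. We show that $\mu(V_n)\to0$, contrary to Lemma \ref{paths}.

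Let $\omega\in V_n$, and let $\omega_i=s_i\cdots s_1\omega$, $0\le i<n$, be a path in $V$. By (a) there are $F_1,\dots,F_{n-1}\in\cF$ with $(F_i)_*\cM_{\theta(\omega_{i-1})}\subseteq\cM_{\theta(\omega_i)}$. For $z\in A^\Z$ put $z_i=F_i\cdots F_1(z)$. If $z$ is distributed according to some $\nu\in\cM_{\theta(\omega)}$, then the distribution of $z_i$ belongs to $\cM_{\theta(\omega_i)}$. By (c), the set
\[
J=\{i<n: d_{k,N}(z_i[-N,N])=\lambda_k(\theta(\omega_i))\}
\]
has expected size at least $n/2$. Fix $z$ with $|J|\ge n/2$. By (b),
\begin{equation}\label{predict}
\chi(s_i\cdots s_1\omega)=D\big(d_{k,N}(z_i[-N,N]),\ell(\omega_i)\big)\qquad\text{for }i\in J.
\end{equation}

Call the tuple
\[
\big((s_i)_i,\ (F_i)_i,\ (\ell(\omega_i))_i,\ J,\ z[-N-rn,N+rn]\big)
\]
a \textbf{record} of $\omega$. The number of possible records is at most
\[
4^n\,|\cF|^n\,L^n\,2^n\,|A|^{2N+1+2rn}=|A|^{2N+1}Q^n.
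\]
A record determines all the words $z_i[-N,N]$, and hence the right-hand sides of \eqref{predict}. It also determines the group elements $s_i\cdots s_1$, which are distinct. So all points with a given record lie in a set on which at least $n/2$ of the variables $\chi(\gamma\omega)$ take prescribed values. That set has measure at most $M^{-n/2}$. Every point of $V_n$ has a record, and therefore
\[
\mu(V_n)\le|A|^{2N+1}\big(Q/\sqrt M\big)^n\longrightarrow0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonuniversal}]
Consider either of the two classes, over all the alphabets $\{0,\dots,m-1\}$ at once, and suppose that $E_{\infty T}$ weakly reduces to its conjugacy relation. The orbit relation on the free part of $\Omega$ is treeable, so it reduces to $E_{\infty T}$. Hence it also has a weak reduction $\theta$ to that conjugacy relation.

The least $m$ such that $\theta(\omega)$ is conjugate to a system over $\{0,\dots,m-1\}$ is an invariant Borel function of $\omega$. By ergodicity it is constant on an invariant conull Borel set $\Omega_0$. Use the Lusin--Novikov theorem to choose such a system in a Borel way for $\omega\in\Omega_0$. Conjugacy classes are countable, so the resulting map is again a weak reduction. It takes values in systems over one alphabet, which contradicts Lemma \ref{readable} and Theorem \ref{bernoulli}.
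\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Systems with specification are entropy minimal by Proposition \ref{basic}, so Theorem \ref{nonuniversal} applies.
\end{proof}

\section{Remarks and questions}

Theorem \ref{exact} gives a second proof that $\Espec(A)$ is not universal. Automorphisms preserve the finite sets $P_m(A)$, a fact used in \cite{BLR} to show that $\Aut(A^\Z)$ is residually finite. Hence the action on $\cR(A)$ is an inverse limit of actions on finite sets. Hjorth \cite{Hjorth} proved that $E_{\infty T}$ does not reduce to the orbit relation of any such action; see also \cite{ET}. This route does not cover infinite minimal systems, which have no periodic points. We do not know whether $\Espec(A)$ is the most complicated relation of this kind.

\begin{question}
Let an action of a countable group be an inverse limit of a sequence of actions on finite sets. Is its orbit relation Borel reducible to $\Espec(\{0,1\})$?
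\end{question}

A transitive symbolic system need not be entropy minimal or have dense periodic points. So neither of our arguments decides the remaining part of the suggestion made in \cite{DKPS}.

\begin{question}
Is conjugacy of transitive symbolic systems, without a distinguished point, a universal countable Borel equivalence relation?
\end{question}

\end{document}
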